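\documentclass{amsart}

\usepackage{amsmath, amssymb, enumerate}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}

\begin{document}

\title[Eigenvalues of orbital graphs]{Eigenvalues of orbital graphs and a quantitative Higman criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The pseudorandom orbital graphs of finite primitive permutation groups are characterized.
In degree $n$, the nontrivial singular values of an orbital graph are at most $n^{-\epsilon}$ times its valency
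if and only if subgroups of index less than $n^{\delta}$ in the stabilizers of two adjacent vertices always generate a transitive group.
Here each of $\epsilon$ and $\delta$ is bounded below in terms of the other, and there are no exceptional families.
For affine groups this gives a necessary and sufficient condition for a power saving in the exponential sums over an orbit of an
irreducible linear group, uniformly in the characteristic and the dimension.
The proof uses the classification of finite simple groups.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a transitive permutation group on a finite set $\Omega$ of size $n$.
Two distinct points $\alpha,\beta$ determine an \emph{orbital graph}, the directed graph on $\Omega$ whose arcs are the images of $(\alpha,\beta)$ under $G$.
Higman's criterion~\cite{Higman} says that $G$ is primitive exactly when all these graphs are connected.
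This is really a statement about generation: apart from groups of prime order, $G$ is primitive exactly when
the stabilizers $G_\alpha$ and $G_\beta$ generate $G$ for all $\alpha\ne\beta$.

It is natural to ask how well connected the orbital graphs are.
Liebeck, Macpherson and Tent~\cite{LMT} studied classes of primitive groups whose orbital graphs have bounded diameter.
For an affine primitive group $HV$, where $V$ has dimension $d$ over $\F_p$ and $1<H\le\GL(V)$ is irreducible,
Mar\'oti and Skresanov~\cite{MS} bounded the diameters in terms of $d$ and $\log|V|/\log|H|$.
Skresanov~\cite{Sk} obtained a bound polynomial in $d$ when $p$ divides $|H|$, and Rekv\'enyi~\cite{Re} studied affine groups of small orbital diameter.

We consider a stronger property. Let $\lambda=\lambda(G,\alpha,\beta)$ be the second largest singular value of the adjacency matrix of the orbital graph,
divided by the valency. For an undirected graph this is the largest absolute value of a nontrivial normalized eigenvalue.
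A bound $\lambda\le n^{-\epsilon}$ implies bounded diameter. It also implies that the random walk equidistributes in boundedly many steps,
and that edges are evenly distributed between any two sets of size much larger than $n^{1-\epsilon}$.

In the affine case the eigenvalues are exponential sums over orbits of $H$, and such bounds have a long history.
Bourgain, Glibichuk and Konyagin~\cite{BGK} proved one for every subgroup of $\F_p^\times$ of order at least $p^\delta$.
Bourgain and Chang~\cite{BC} treated subgroups of $\F_q^\times$ which have small intersection with every proper subfield.
Peluse~\cite{P} obtained a saving $p^{-\epsilon}$ for an orbit $\Delta$ of a subgroup of $\GL_d(p)$, provided that $|\Delta|\ge p^\delta$ and
$|\Delta\cap P|\le|\Delta|^{1-\gamma}$ for all affine hyperplanes $P$. Her $\epsilon$ depends on $\delta$, $\gamma$ and $d$.
Her hypothesis cannot give a result for large $d$: some hyperplane contains $|\Delta|/p$ points of $\Delta$,
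so $|\Delta|\ge|V|^\delta$ would force $d\le1/(\gamma\delta)$.
Outside the affine case, Gluck's estimate for character ratios~\cite{Gluck} is a bound of the same kind for the group $T\times T$ acting on $T$,
where $T$ is simple of Lie type and bounded rank.

Our main result decides when such a bound holds, for every orbital graph of every primitive group.
Let $m=m(G,\alpha,\beta)$ be the least integer such that some subgroups $A_0\le G_\alpha$ and $B_0\le G_\beta$, each of index at most $m$,
generate an intransitive group.

\begin{theorem}\label{main}
Let $G$ be a primitive permutation group of degree $n$, and let $\alpha\neq\beta$ be two points.
\begin{enumerate}
\item We have $\lambda>1/(4m^2)$.
\item For every $\delta>0$ there is $\epsilon>0$, depending on $\delta$ only, such that $m\ge n^\delta$ implies $\lambda\le n^{-\epsilon}$.
\end{enumerate}
Thus $\log(1/\lambda)/\log n$ is bounded away from zero on a class of orbital graphs if and only if $\log m/\log n$ is.
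\end{theorem}

For affine groups the condition has a simple form. Given $H\le\GL(V)$ and a nonzero $v\in V$, let $\mu(H,v)$ be the least index of
a subgroup $K\le H$ whose orbit $Kv$ lies in an affine hyperplane over $\F_p$. Put
$$ \Lambda(H,v)=\max_{0\ne\xi\in V^*}\Bigl|\frac1{|H|}\sum_{h\in H}e^{2\pi i\,\xi(hv)/p}\Bigr|, \qquad V^*=\Hom(V,\F_p). $$

\begin{corollary}\label{sums}
For every $\delta>0$ there is $\epsilon>0$ with the following property. Let $V$ be a finite vector space of any dimension over any prime field,
let $H\le\GL(V)$ be irreducible, and let $0\neq v\in V$. Then $\Lambda(H,v)>1/(4\mu(H,v)^2)$, and
$$ \mu(H,v)\ge|V|^\delta \quad\text{implies}\quad \Lambda(H,v)\le|V|^{-\epsilon}. $$
The same holds for an arbitrary subgroup $H$ of $\GL_D(q)$ acting on $V=\F_q^D$, with $\epsilon$ depending on $\delta$ and $D$ but not on $q$.
\end{corollary}

This contains the three estimates from~\cite{BGK,BC,P} described above. For instance, Peluse's hypothesis gives $\mu(H,v)\ge|\Delta|^\gamma$.
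We also obtain diameter bounds which, in contrast to those of~\cite{MS}, do not involve the dimension.

\begin{corollary}\label{diam}
An orbital graph of a primitive group of degree $n$ with $m\ge n^\delta$ has directed diameter bounded in terms of $\delta$.
In particular, this holds for all orbital graphs of $HV$ if every subgroup of $H$ of index less than $|V|^\delta$ acts irreducibly and nontrivially on $V$.
\end{corollary}

One ingredient of Theorem~\ref{main} is the following result on linear groups, which does not need primitivity.
We write $f=f(G)$ for the least degree of a nontrivial irreducible constituent of the permutation character.

\begin{theorem}\label{linear}
For every $D\ge1$ and $\delta>0$ there is $\epsilon>0$ with the following property.
Let $G$ be a finite subgroup of $\GL_D(F)$, for any field $F$, acting transitively on a set of size $n$, and let $\alpha\ne\beta$ be two points.
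If $m\ge n^\delta$ and $f\ge n^\delta$, then $\lambda\le n^{-\epsilon}$.
\end{theorem}

Theorem~\ref{linear} is proved by the method of Bourgain and Gamburd~\cite{BG}, together with the description of approximate subgroups
of linear groups by Eberhard, Murphy, Pyber and Szab\'o~\cite{EMPS}. The idea of applying growth in linear groups to sums over orbits is Peluse's.
To remove the bound on the dimension, we show that the condition $m\ge n^\delta$ leaves only two possibilities.
Either a subgroup of small index is linear of bounded dimension, or the graph has valency $n^{1-o(1)}$ and a trace estimate applies.
In the affine case the structural argument follows the approach of~\cite{LMT}, where small orbits are used to detect large diameter.
This reduction depends on the classification of finite simple groups. We do not obtain an explicit $\epsilon$,
and we do not know whether part~(2) of Theorem~\ref{main} holds for all transitive groups.

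Section~\ref{secPrelim} collects the preliminaries. Section~\ref{secElem} contains two elementary estimates and the proof of part~(1) of Theorem~\ref{main}.
Theorem~\ref{linear} is proved in Section~\ref{secLinear}. Part~(2) of Theorem~\ref{main} is proved in Section~\ref{secAffine} for affine groups
and in Section~\ref{secNonaffine} for the others. The corollaries are deduced in Section~\ref{secCor}, and Section~\ref{secExamples} gives examples.

\section{Preliminaries}\label{secPrelim}

Groups act on the left. Throughout, $G$ is transitive on $\Omega$, and we write $A=G_\alpha$ and $B=G_\beta$.
The valency of the orbital graph is $\kappa=|A:A\cap B|$.
Let $\ell^2_0(\Omega)$ be the space of functions on $\Omega$ with sum zero, and let $\mathcal T$ be the operator which averages a function over out-neighbours.
Then $\lambda$ is the norm of $\mathcal T$ on $\ell^2_0(\Omega)$.

In a unitary representation of $G$, let $P_A$ and $P_B$ be the orthogonal projections onto the vectors fixed by $A$ and by $B$.
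The next lemma identifies $\lambda$ with the cosine of the angle between $A$ and $B$, a quantity familiar from work on property~(T), see~\cite{DJ}.

\begin{lemma}\label{angle}
In every unitary representation of $G$ without nonzero invariant vectors we have $\|P_AP_B\|\le\lambda$. Equality holds for $\ell_0^2(\Omega)$.
\end{lemma}
\begin{proof}
Let $\beta=g_0\alpha$. For an irreducible representation $\pi$, the $\pi$-isotypic part of $\ell^2(\Omega)$ is spanned by the functions
$g\alpha\mapsto\langle x,\pi(g)y\rangle$ with $y$ fixed by $A$. The operator $\mathcal T$ replaces $y$ by $P_A\pi(g_0)y$.
Its norm on this part is therefore $\|P_A\pi(g_0)P_A\|=\|P_AP_B\|$. If $\pi$ does not occur in $\ell^2(\Omega)$, then $P_A=0$.
\end{proof}

In particular, $\lambda<1$ whenever $m>1$. Since there are finitely many permutation groups of each degree,
it suffices to prove Theorem~\ref{main}~(2) and Theorem~\ref{linear} for large $n$.

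\begin{lemma}\label{subgroup}
If $G_1\le G$ has index less than $m$, then $G_1$ is transitive, and
$$ m(G_1,\alpha,\beta)\ge m/|G:G_1|, \qquad \lambda(G_1,\alpha,\beta)\ge\lambda. $$
\end{lemma}
\begin{proof}
The subgroups $A_1=A\cap G_1$ and $B_1=B\cap G_1$ have index at most $|G:G_1|$ in $A$ and $B$, which gives the first two claims.
The last follows from Lemma~\ref{angle}, as $P_AP_B=P_A(P_{A_1}P_{B_1})P_B$.
\end{proof}

\begin{lemma}\label{affine}
Let $H\le\GL(V)$ and $0\ne v\in V$. Take $G=HV$, $\alpha=0$ and $\beta=v$.
Then $\lambda=\Lambda(H,v)$ and $m\le\mu(H,v)\le m^2$. Moreover, $f$ is the least size of a nonzero orbit of $H$ on $V^*$, and $f\ge\mu(H,v)$.
\end{lemma}
\begin{proof}
The characters of $V$ diagonalize $\mathcal T$, and those in one $H$-orbit span an irreducible $G$-module. This gives the values of $\lambda$ and $f$.
The stabilizer of a nonzero $\xi\in V^*$ keeps $v$ in a level set of $\xi$, so $f\ge\mu(H,v)$.

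For $K\le H$, let $W_K$ be the span of the vectors $kv-v$, $k\in K$. It is a $K$-submodule, and it is proper exactly when $Kv$ lies in an affine hyperplane.
The group generated by $K$ and its conjugate under translation by $v$ is $KW_K$. Hence $m\le\mu(H,v)$.
Conversely, suppose that $K_1\le H$ and the conjugate of $K_2\le H$ generate an intransitive group. Then $W_{K_1\cap K_2}\neq V$, so $\mu(H,v)\le m^2$.
\end{proof}

By a \emph{classical group} we mean one of the groups $\SL$, $\mathrm{Sp}$, $\mathrm{SU}$, $\Omega$ acting on its natural module $M$.
Orthogonal groups of odd dimension are taken in odd characteristic only. Dimension and linear independence in $M$ refer to its full field of scalars.

\begin{lemma}\label{witt}
Let $Y$ be a classical group whose natural module $M$ has dimension $t$ over $\F_q$.
Let $x_1,\dots,x_s\in M$ and $y_1,\dots,y_{s'}\in M^*$ be two linearly independent lists, where $s'=0$ unless $Y=\SL(M)$.
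If $t$ is large in terms of $s,s'$, then the $Y$-orbit of the tuple $(x_1,\dots,y_{s'})$ has at least $q^{(s+s')t-C}$ elements, where $C$ depends only on $s,s'$.
\end{lemma}
\begin{proof}
The group $Y$ has index at most $4q$ in the full isometry group, or in $\GL(M)$ in the linear case.
By Witt's lemma, or by linear algebra in the linear case, the larger group is transitive on independent tuples with given values of the forms,
respectively of the pairings $y_j(x_i)$. So it is enough to show that each vector of such a tuple can be chosen in $q^{t-O(1)}$ ways, given the previous ones.

The linear conditions confine the new vector to a coset of a subspace of bounded codimension.
This settles the linear and symplectic cases, since the span of the previous vectors has only $q^{O(1)}$ elements.
In the other cases the coset contains a set $x+Z$, where $Z$ is nondegenerate of bounded codimension and $x\in Z^\perp$.
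If $Q$ is the quadratic or Hermitian form, then $Q(x+z)=Q(x)+Q(z)$ for $z\in Z$, and $Q$ takes each of its values at least $q^{\dim Z-2}$ times on $Z$.
\end{proof}

\section{Elementary eigenvalue estimates}\label{secElem}

The results of this section hold for all transitive groups.
The upper bound below is the multiplicity argument of Sarnak and Xue~\cite{SX}, see also~\cite{Gill}.

\begin{proposition}\label{elementary}
We have
$$ \frac1{2f}\le\lambda\le\Bigl(\frac{n}{\kappa f}\Bigr)^{1/2}. $$
\end{proposition}
\begin{proof}
The trace of $\mathcal T^*\mathcal T$ is $n/\kappa$. The eigenspace of $\lambda^2$ in $\ell^2_0(\Omega)$ is $G$-invariant, so its dimension is at least $f$.
This proves the upper bound.

Let $\pi$ be a nontrivial constituent of degree $f$, and choose unit vectors $x$ and $y$ fixed by $A$ and $B$ respectively.
By Lemma~\ref{angle}, $|\langle x,y\rangle|\le\lambda$.
The invariant vectors of $\pi\otimes\bar\pi$ form a line, and $x\otimes\bar x$ and $y\otimes\bar y$ have the same projection to it, of squared norm $1/f$.
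Applying Lemma~\ref{angle} to the complement of this line gives $|\langle x,y\rangle|^2\ge1/f-\lambda$. Hence $1/f\le\lambda^2+\lambda\le2\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}~(1)]
Let $L=\langle A_0,B_0\rangle$ be intransitive, where $A_0\le A$ and $B_0\le B$ have index at most $m$.
Every point of $L\alpha$ has at least $\kappa/m$ out-neighbours in $L\beta$, and every point of $L\beta$ has at least $\kappa/m$ in-neighbours in $L\alpha$.
Let $s$ be the larger of $|L\alpha|$ and $|L\beta|$. Then
$$ s/m\le\langle\mathcal T1_{L\beta},1_{L\alpha}\rangle\le s^2/n+\lambda s. $$
If $s\le n/(2m)$, this gives $\lambda\ge1/(2m)$.

Otherwise $|L|\ge s|A|/m>|G|/(2m^2)$. As $L$ is intransitive, it fixes a nonzero vector of $\ell_0^2(\Omega)$.
This vector generates a $G$-module of dimension less than $2m^2$. So $f<2m^2$, and Proposition~\ref{elementary} applies.
\end{proof}

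\section{Proof of Theorem~\ref{linear}}\label{secLinear}

We need two results on approximate subgroups. A symmetric set $\A$ containing $1$ is a \emph{$K$-approximate subgroup}
if $\A^2$ is covered by $K$ left translates of $\A$. In that case $|\A^j|\le K^{j-1}|\A|$ for all $j\geq 1$.
For a measure $\nu$ on a finite group, put $\|\nu\|^2=\sum_g\nu(g)^2$.

\begin{proposition}[{\cite{BG}, see \cite[Lemma~1.4.1]{Tao}}]\label{BSG}
There is an absolute constant $C$ with the following property. Let $K\ge2$, and let $\nu$ be a symmetric probability measure on a finite group
with $\|\nu*\nu\|\ge\|\nu\|/K$. Then there are a $K^C$-approximate subgroup $\A$ and an element $x$ such that
$|\A|\le K^C/\|\nu\|^2$ and $\nu(x\A)\ge K^{-C}$.
\end{proposition}

\begin{proposition}[{\cite{EMPS}}]\label{EMPS}
For every $D$ there is a constant $C$ with the following property. Let $F$ be a field and $K\ge2$, and let $\A\subseteq\GL_D(F)$ be a finite symmetric set
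with $|\A^3|\le K|\A|$. Then there are subgroups $N\trianglelefteq\Gamma\trianglelefteq\langle\A\rangle$ such that
$\A$ is covered by $K^C$ cosets of $\Gamma$, the quotient $\Gamma/N$ is nilpotent, and $N\subseteq\A^C$.
\end{proposition}

In the rest of this section $C$ denotes constants depending only on $D$, not always the same.
Let $\eta>0$ be sufficiently small in terms of $D$ and $\delta$. Put $K=n^\eta$, and assume that $n$ is so large that $K\ge2$.

Let $u_A$ and $u_B$ be the uniform probability measures on $A$ and $B$. Define
$$ \nu_0=u_A*u_B*u_A, \qquad \nu_{i+1}=\nu_i*\nu_i. $$
These measures are symmetric and constant on left cosets of $A$, so $1/|G|\le\|\nu_i\|^2\le n/|G|$.
Consequently $\|\nu_{i+1}\|\ge\|\nu_i\|/K$ for some $i\le1/(2\eta)$. Write $\nu=\nu_i$.
Let $\A$ and $x$ be given by Proposition~\ref{BSG}, and let $N\trianglelefteq\Gamma$ be given by Proposition~\ref{EMPS} for $\A$.

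\begin{lemma}\label{Ntransitive}
The group $N$ is transitive on $\Omega$.
\end{lemma}
\begin{proof}
Some coset $y\Gamma$ has measure $\theta=\nu(y\Gamma)\ge K^{-C}$.
The measure $\nu$ is the law of a product $abz$ of independent elements, with $a$ uniform in $A$ and $b$ uniform in $B$.
So we can fix $z$ in such a way that
$$ E=\{(a,b)\in A\times B\mid abz\in y\Gamma\} $$
has density at least $\theta$ in $A\times B$. The rows and columns in which $E$ has density less than $\theta/2$ cannot cover $E$.
Choose $(a_0,b_0)\in E$ lying in no such row or column, and put $\Gamma_1=(b_0z)\Gamma(b_0z)^{-1}$.
If $(a,b_0)\in E$, then $a_0^{-1}a\in\Gamma_1$. If $(a_0,b)\in E$, then $bb_0^{-1}\in\Gamma_1$.
Thus $A\cap\Gamma_1$ and $B\cap\Gamma_1$ have index at most $2/\theta$ in $A$ and $B$, and $2/\theta<n^\delta$ by the choice of $\eta$.
Since $m\ge n^\delta$, they generate a transitive group. In particular $\Gamma_1$ is transitive, and these two subgroups are conjugate in $\Gamma_1$.

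Let $N_1\trianglelefteq\Gamma_1$ be the corresponding conjugate of $N$, and suppose that it is intransitive.
Then $N_1(A\cap\Gamma_1)$ lies in a maximal subgroup $L$ of $\Gamma_1$, which is normal because $\Gamma_1/N_1$ is nilpotent.
So $L$ contains $B\cap\Gamma_1$ as well, and is therefore transitive.
This is impossible for a proper subgroup containing a point stabilizer.
\end{proof}

Since $\nu(x\A)\ge K^{-C}$, the set $x\A$ contains a proportion at least $K^{-C}$ of some left coset of $A$.
Taking quotients of such elements shows that $|A\cap\A^2|\ge K^{-C}|A|$.
By Lemma~\ref{Ntransitive}, $N$ meets each of the $n$ left cosets of $A$. Therefore
$$ |\A^{C}|\ge|N\cdot(A\cap\A^2)|\ge n\,|A\cap\A^2|\ge K^{-C}|G|. $$
It follows that $|\A|\ge K^{-C}|G|$, and hence $|G|\,\|\nu\|^2\le K^C$.

By Lemma~\ref{angle} there is a nontrivial constituent $\pi$ of $\ell^2(\Omega)$ in which $\|P_AP_B\|=\lambda$.
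The operator $\pi(\nu)=(P_AP_BP_A)^{2^i}$ has norm $\lambda^{2^{i+1}}$. Plancherel's formula now gives
$$ n^\delta\lambda^{2^{i+2}}\le(\deg\pi)\,\|\pi(\nu)\|_{\mathrm{HS}}^2\le|G|\,\|\nu\|^2\le K^C\le n^{\delta/2}. $$
As $i\le1/(2\eta)$, Theorem~\ref{linear} is proved.

\section{Proof of Theorem~\ref{main} for affine groups}\label{secAffine}

In this section and the next we argue by contradiction, using sequences of groups with $n\to\infty$.
The index of the sequence is suppressed, and we pass to subsequences freely.
The letter $c$ denotes positive constants, not always the same, which do not depend on the term of the sequence.
A quantity is called \emph{small} if it is at most $n^{o(1)}$.

Call a sequence of triples $(G,\alpha,\beta)$ \emph{bad} if $m\ge n^c$ and $1/\lambda$ is small.
If Theorem~\ref{main}~(2) fails, then there is a bad sequence of primitive groups.
By Lemma~\ref{subgroup}, a bad sequence remains bad when $G$ is replaced by a subgroup of small index.
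Theorem~\ref{linear} and Proposition~\ref{elementary} show that
\begin{equation}\label{twoways}
\parbox{0.85\textwidth}{a sequence with $f\ge n^c$ is not bad if the groups are linear of bounded dimension, or if $n/\kappa$ is small.}
\end{equation}

We will use the theorem of Landazuri and Seitz~\cite{LS} in the following form. If $T$ is a simple group of Lie type of rank $\ell$ over $\F_r$,
then every nontrivial irreducible projective representation of $T$ in a characteristic not dividing $r$ has degree at least $r^{c\ell}$, with $c$ absolute.
Here $\ell$ is the rank of the ambient algebraic group. Recall also that $|\Aut T|\le r^{O(\ell^2)}$ and $|\Out T|=O(\ell\log r)$.

\begin{lemma}\label{natural}
Let $U$ be a vector space of dimension $u\to\infty$ over $F=\F_q$, of characteristic $p$. Let $S\le\GL(U)$ be absolutely irreducible.
Assume that $S$ is quasisimple, or that $S$ is nilpotent and all its characteristic abelian subgroups consist of scalars.
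Suppose that every orbit of the normalizer $\mathcal N$ of $S$ on the $1$-spaces of $U$ has size at least $q^{cu}$.
Then $S$ is a classical group in characteristic $p$, and over $\overline F$ the module $U$ is a Frobenius twist of the natural module or of its dual.
\end{lemma}
\begin{proof}
The group $\mathcal N/F^\times$ embeds in $\Aut S$, acts trivially on $Z(S)$, and has order at least $q^{cu}$.

Suppose that $S$ is nilpotent. Its class is $2$, since otherwise the penultimate nontrivial term of the lower central series would be abelian and noncentral.
Representatives of distinct cosets of $Z(S)$ are eigenvectors for the conjugation action of $S$ on $\End(U)$, with distinct characters.
So $|S:Z(S)|\le u^2$. Hence $\mathcal N$ induces at most $(u^2)^{2\log_2u}$ automorphisms of $S/Z(S)$,
and those automorphisms of $S$ which are trivial on $S/Z(S)$ and on $Z(S)$ number $|\Hom(S/Z(S),Z(S))|\le u^2$.
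Thus $\log|\mathcal N/F^\times|=O(\log^2u)$, a contradiction.

So $S$ is quasisimple and $|S|\to\infty$. If $S$ is of Lie type in a characteristic other than $p$, the Landazuri--Seitz bound gives
$\log|\Aut S|=O(\log^2u)$, which is again impossible.
If $S/Z(S)=\Alt(t)$, then $t\to\infty$ and $u=O(t\log t)$. By results of James and Wagner (see~\cite[\S5.3]{KL}),
for large $t$ the only irreducible module of $\Alt(t)$ or its double cover with dimension between $2$ and $t(t-5)/4$ is the fully deleted permutation module.
There the $1$-space spanned by a difference of two basis vectors has an orbit of size at most $t^2\le(u+2)^2$, a contradiction.

It remains to consider $S$ of Lie type of rank $\ell$ over $\F_r$, where $r=p^a$.
By Steinberg's tensor product theorem (see~\cite[\S5.4]{KL}), $U\otimes\overline F$ is a tensor product of Frobenius twists $M_i^{(p^i)}$
of uniquely determined restricted modules $M_i$, $i\in\mathbb Z/a\mathbb Z$. Let $I$ be the set of $i$ for which $M_i$ is nontrivial.
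Twisting by the $p$-th power map shifts $I$ by one step. As $U$ is defined over $\F_q$, the set $I$ is invariant under the shift by $\log_pq$.
It follows that $r\le q^{|I|}$. From $|\Aut S|\ge q^{cu}$ we get
$$ (\ell+1)^{|I|}\le u=O(\ell^2|I|). $$
Since $|I|\le\log_2u$, this forces $\ell\to\infty$. Hence $S$ is of classical type, $|I|\le2$ and $u=O(\ell^2)$.

By L\"ubeck's theorem~\cite[Theorem~5.1]{Lu}, for $\ell>11$ a nontrivial restricted irreducible module of dimension at most $\ell^3/8$
has highest weight $\omega_1$, $\omega_2$ or $2\omega_1$, or, in type $A_\ell$, the dual of one of these or $\omega_1+\omega_\ell$.
Here $\omega_1$ is the highest weight of the natural module. Apart from the natural module and its dual, these modules have dimension at least $c\ell^2$.
The highest weight line of $U$ is the fixed space of a Sylow $p$-subgroup of $S$ (see~\cite[\S2.8]{GLS}), so it is defined over $F$.
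By the list of weights, its stabilizer contains a parabolic subgroup of index $r^{O(\ell)}$.
Its $\mathcal N$-orbit thus has size at most $r^{O(\ell)}|\Out(S/Z(S))|\le q^{O(\ell)}$.
Therefore $u=O(\ell)$. So $|I|=1$, and the nontrivial factor is the natural module or its dual.
\end{proof}

\begin{proposition}\label{structure}
Let $H\le\GL(W)$ be irreducible, where $W$ is a vector space over $\F_p$ of size $n\to\infty$.
Suppose that all nonzero orbits of $H$ have size at least $n^c$.
Then $H$ has a subgroup $Y$ of small index for which one of the following holds.
\begin{enumerate}
\item $W$ is a vector space of bounded dimension over some finite field, and $Y$ acts linearly over this field.
\item $Y=Y_1\times\dots\times Y_b$ and $W=W^{(1)}\oplus\dots\oplus W^{(b)}$, with $b$ bounded, and $Y_j$ acts trivially on $W^{(i)}$ for $i\ne j$.
Each $Y_j$ is a classical group whose natural module $M$ has dimension tending to infinity.
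As an $\F_pY_j$-module, $W^{(j)}$ is a direct sum of boundedly many copies of $M$ and $M^*$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $W=W_1\oplus\dots\oplus W_k$ be a decomposition permuted by $H$, with $k$ maximal.
The stabilizer of $W_1$ induces a primitive irreducible group $X$ on $W_1$.
The orbit of a vector of $W_1$ has size at most $kn^{1/k}$, and $k\le\log_2n$. So $k$ is bounded, and all nonzero orbits of $X$ have size at least $n^c$.

Let $F=\F_q$ be a subfield of $\End(W_1)$ which is maximal among those normalized by $X$. Put $X_0=C_X(F)$ and $D=\dim_FW_1$.
Then $|X:X_0|\le\log_2n$. If $D$ is bounded, (1) holds for the subgroup which fixes each $W_i$ and commutes there with the corresponding conjugate of $F$.
So assume that $D\to\infty$. Since $n=q^{kD}$, every quantity of size $q^{o(D)}$ is now small.

\emph{Step 1: a tensor decomposition.}
Let $L\le X_0$ be normal in $X$, and let $FL$ be its $F$-span in $\End(W_1)$.
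The radical of $FL$ is zero, because $X$ is irreducible. The centre of $FL$ is a field, because $X$ is primitive, and it equals $F$ by maximality.
So $FL$ is a full matrix algebra over $F$. In particular, $L$ consists of scalars if it is abelian.

Let $L_1,\dots,L_s$ be the nonabelian Sylow subgroups of the Fitting subgroup of $X_0$, together with the components of $X_0$.
They commute pairwise, and with some scalars they generate the generalized Fitting subgroup $F^*(X_0)$.
Each $FL_i$ is a full matrix algebra over $F$, of degree $u_i\ge2$ say.
For a component $L_i$ this follows from the same fact for the product $L$ of all components:
the radical of $FL_i$ generates a nilpotent ideal of $FL$, and the centre of $FL_i$ is central in $FL$. Hence
$$ W_1=U_1\otimes\dots\otimes U_s\otimes U_0, \qquad \dim U_i=u_i \quad (1\le i\le s), $$
where $L_i$ acts absolutely irreducibly on $U_i$ and trivially on the other factors.
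The subgroup $X_1$ of $X_0$ normalizing every $L_i$ preserves this decomposition. Its index is small, as $s\le\log_2D$.

Divide the factors into two groups, with total dimensions $d_1\le d_2$. A pure tensor has an $X_1$-orbit of size at most $q^{d_1+d_2}$.
Thus $d_1+d_2\ge cd_1d_2$, and $d_1$ is at most some constant $C$.
Add factors one at a time until the dimension first exceeds $C$. The remaining factors then have total dimension at most $C$.
This shows that one factor has dimension at least $D/C^2$.

The centralizer of $F^*(X_0)$ in $X_0$ is its centre, which consists of scalars.
So $|X_0|\le q^{(u_1\cdots u_s)^2}$, and $u_1\cdots u_s\to\infty$. The large factor is therefore not $U_0$, and we may assume that it is $U=U_1$.
Write $W_1=U\otimes U'$ and $S=L_1$. Then $\dim U'$ is bounded, and $S$ is normal in $X$, since $u_i$ is bounded for $i>1$.

\emph{Step 2: the group $S$.}
Let $\mathcal N$ be the normalizer of $S$ in $\GL(U)$. The $X_1$-orbit of $w\otimes w'$ is at most $|U'|$ times as large as the $\mathcal N$-orbit of the $1$-space $Fw$.
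Hence Lemma~\ref{natural} applies, and $S$ is a classical group with natural module $M$ of dimension $u_1$.
By Clifford's theorem, the $\F_pS$-module $W_1$ is then a direct sum of copies of $M$ and $M^*$.

The index $|X:S|$ is at most $|X:X_0|\,|\Out S|\,|\GL(U')|$, which is small.
A vector in one copy of $M$ or $M^*$ has an $X$-orbit of size at most $|M|\,|X:S|$. So $|M|\ge n^c$, and the number of copies is bounded.

\emph{Step 3: the group $Y$.}
Let $S_i\le\GL(W_i)$ be the conjugates of $S$, and put $Y_0=H\cap(S_1\times\dots\times S_k)$. This is a normal subgroup of small index in $H$.
Its projection to $S_i$ is a normal subgroup of small index, so it is all of $S_i$, because $|S/Z(S)|\ge|M|\ge n^c$.
Thus $Y_0/Z(Y_0)$ is a subdirect product of copies of $S/Z(S)$, and hence a direct product of such copies.
The derived subgroup $Y$ of $Y_0$ is a central product of quasisimple groups $Y_1,\dots,Y_b$ with $b\le k$.
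It has small index, since $Y_0=YZ(Y_0)$ and $|Z(Y_0)|\le|Z(S)|^k$.

For each $i$, exactly one $Y_j$ acts nontrivially on $W_i$, and it induces $S_i$. Let $W^{(j)}$ be the sum of the $W_i$ on which $Y_j$ acts nontrivially.
Two surjections from the universal cover of $S$ onto $S_i$ differ by an automorphism.
In large dimension, twisting $M$ by an automorphism gives an $\F_p$-module isomorphic to $M$ or $M^*$. This proves~(2).
\end{proof}

Now suppose that $(HV,0,v)$ is a bad sequence of affine primitive groups.
By Lemma~\ref{affine}, $f\ge m\ge n^c$, so Proposition~\ref{structure} applies to $W=V^*$. Its conclusions pass to the dual space $V$.
The sequence $(YV,0,v)$ is bad, and by Lemma~\ref{affine} it also satisfies $f\ge n^c$.

In case~(1), the group $YV$ is linear of bounded dimension. This contradicts~\eqref{twoways}.

In case~(2), write $v=\sum_jv_j$ according to the decomposition $V=\bigoplus_jV^{(j)}$. We have $\mu(Y,v)>1$, so $v_j$ generates $V^{(j)}$ as a $Y_j$-module.
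Write $V^{(j)}$ as a sum of copies of $M$ and $M^*$, where $M^*$ is needed only in the linear case. Let $\F_{q_0}$ be the field of scalars of $M$.
The components of $v_j$ in the copies of $M$ are linearly independent over $\F_{q_0}$,
since a relation would give a nonzero module homomorphism $V^{(j)}\to M$ killing $v_j$. The same holds for the copies of $M^*$.
By Lemma~\ref{witt}, $|Y_jv_j|\ge|V^{(j)}|\,q_0^{-O(1)}$, and $q_0$ is small because $\dim M\to\infty$.
Multiplying over $j$, we find that $n/|Yv|$ is small. This also contradicts~\eqref{twoways}, and the affine case is complete.

\section{Proof of Theorem~\ref{main} for groups with nonabelian socle}\label{secNonaffine}

Suppose that $(G,\alpha,\beta)$ is a bad sequence of primitive groups with socle $N=T_1\times\dots\times T_k$,
where the $T_i$ are copies of a nonabelian simple group $T$. By the O'Nan--Scott theorem~\cite{ONS}, one of the following holds.
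\begin{enumerate}[(a)]
\item $N_\alpha=R_1\times\dots\times R_k$, where the subgroups $R_i<T_i$ have equal orders, and $T_i$ acts on $\Delta_i=T_i/R_i$
as the socle of an almost simple primitive group.
\item $N_\alpha=1$.
\item $N_\alpha$ is a direct product of full diagonal subgroups, whose supports partition $\{1,\dots,k\}$ into sets of size at least $2$.
\end{enumerate}

\begin{lemma}\label{reduction}
There is a bad sequence of alternating or simple classical groups $T$, of degree or dimension tending to infinity,
each acting as the socle of an almost simple primitive group.
\end{lemma}
\begin{proof}
Let $I=\{1\}$ in cases (a) and (b). In case (c), let $I$ consist of two indices from one support.
The group $N_I=\prod_{i\notin I}T_i$ is intransitive and has at most $n^{2/k}$ orbits, all of the same size.
Its normalizer $A_I$ in $A$ has index at most $k^2$. So $A_IN_I$ is an intransitive subgroup of $G$ of index at most $k^2n^{2/k}$.
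By Lemma~\ref{subgroup}, this index is at least $m\ge n^c$. As $k\le\log_2n$, it follows that $k$ is bounded.

Since $n\le|T|^k$, we have $|T|\to\infty$. The Landazuri--Seitz bound gives $|\Out T|=O(\log n)$, so $|G:N|\le k!\,|\Out T|^k$ is small.
Hence $(N,\alpha,\beta)$ is bad.
If $T$ is of Lie type and bounded rank, then $N$ is linear of bounded dimension and $f(N)\ge|T|^c\ge n^c$. This contradicts~\eqref{twoways}.
So $T$ is alternating or classical, of degree or dimension tending to infinity. In particular, it has a proper subgroup $P$ of index $|T|^{o(1)}$.

In cases (b) and (c) we have $|T|\le n^2$, so $|T:P|$ is small.
In case (b), the subgroup $P\times N_I$ is intransitive. In case (c), so is $P\times P\times N_I$, where the two factors indexed by $I$ are identified by the diagonal subgroup.
Both possibilities contradict Lemma~\ref{subgroup}.

Therefore (a) holds, and $\Omega=\Delta_1\times\dots\times\Delta_k$ as an $N$-set. As $m(N,\alpha,\beta)>1$, the points $\alpha$ and $\beta$ differ in every coordinate.
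A pair of subgroups of the stabilizers in $T_i$ can be multiplied by the full stabilizers in the other factors.
This shows that $m(T_i,\alpha_i,\beta_i)\ge m(N,\alpha,\beta)$ for all $i$.
Irreducible representations of $N$ are tensor products, so Lemma~\ref{angle} gives $\lambda(N,\alpha,\beta)\le\max_i\lambda(T_i,\alpha_i,\beta_i)$.
Thus one of the factors yields a bad sequence.
\end{proof}

We change notation, so that $(T,\alpha,\beta)$ is the sequence from Lemma~\ref{reduction}, acting on a set $\Omega$ of size $n$ with stabilizers $A$ and $B$.
By~\eqref{twoways}, it is enough to show that $f\ge n^c$ and that $n/\kappa$ is small.

Liebeck and Shalev~\cite[Theorem~1.3]{LSh} proved that an almost simple primitive group has bounded base size, and hence order at most $n^{O(1)}$,
unless its action is standard. The standard actions of $\Alt(t)$ are those on subsets and on partitions into equal parts.
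Those of a classical group are the actions on an orbit of subspaces of the natural module, on pairs of subspaces of complementary dimensions
in the linear case, and on quadratic forms of one type in the symplectic case in characteristic $2$.

Let $T=\Alt(t)$. For large $t$ no proper subgroup of $T$ is $6$-transitive (see~\cite[Chapter~4]{Cameron}).
Equivalently, the pointwise stabilizer of six letters is intransitive on $\Omega$. By Lemma~\ref{subgroup}, $n\le t^{O(1)}$.
So the action is standard. It is not on partitions, as there are at least $2^{t/4}$ partitions of any given shape with equal nontrivial parts.
Thus $\Omega$ is the set of $j$-subsets, with $j$ bounded.
If $\alpha$ and $\beta$ had a common letter, its stabilizers in $A$ and $B$ would have index $j$ and would generate an intransitive group.
Hence they are disjoint, and $\kappa=\binom{t-j}{j}=(1-o(1))n$. Also $f\ge t-1\ge n^c$, as required.

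Let $T$ be classical, with natural module $M$ of dimension $t$ over $\F_q$. Let $P_2$ be the stabilizer of a totally singular $2$-space
(any $2$-space in the linear case). We use the classification of maximal factorizations by Liebeck, Praeger and Saxl~\cite[Theorem~A]{LPS}.
For large $t$, a parabolic subgroup occurs in such a factorization of $T$ only if it stabilizes a $1$-space, a hyperplane, or a maximal totally singular subspace.
So $T\ne P_2A$, that is, $P_2$ is intransitive on $\Omega$. By Lemma~\ref{subgroup} and the Landazuri--Seitz bound,
$$ q^{ct}\le f<n\le q^{C_0t} $$
for some constant $C_0$. It follows that $f\ge n^c$, that $q$ is small, and that the action is standard.

Suppose first that $\Omega$ consists of quadratic forms, so that $n\le q^t$.
The difference of the forms $\alpha$ and $\beta$ is the square of a nonzero linear functional.
Hence $A\cap B$ fixes the corresponding nonzero vector of $M$.
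Lemma~\ref{witt}, applied to the orthogonal group of $\alpha$, gives $\kappa\ge q^{t-O(1)}$, and $n/\kappa$ is small.

In the remaining cases we may pass to orthogonal complements or annihilators, and identify each $\omega\in\Omega$ with a pair of subspaces
$U_\omega\le M$ and $U'_\omega\le M^*$ of dimensions $j,j'\le t/2$. One of them may be zero, and $j'=0$ unless $T$ is linear. Note that $n\le q^{(j+j')t}$.

The dimensions $j$ and $j'$ are bounded. Indeed, fix an integer $s>2C_0$, and suppose that $j\ge s$.
By Lemma~\ref{witt}, an $s$-dimensional subspace of $U_\alpha$ has at least $q^{st-O(1)}$ images under $T$.
Each image lies in some $U_\omega$, and each $U_\omega$ contains at most $q^{st/2}$ of them. So $n\ge q^{st/2-O(1)}$, which is false for large $t$.
The argument for $j'$ is the same.

Suppose that $U_\alpha\cap U_\beta$ contains a $1$-space $Z$. The stabilizers of $Z$ in $A$ and $B$ have index at most $q^j$, which is small.
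Both preserve the set $\{\omega\mid Z\le U_\omega\}$. This set is nonempty, and it is proper because $T$ acts irreducibly.
This contradicts $m\ge n^c$. Therefore $U_\alpha\cap U_\beta=0$, and similarly $U'_\alpha\cap U'_\beta=0$.
The group $A\cap B$ stabilizes the subspaces $U_\alpha\oplus U_\beta$ and $U'_\alpha\oplus U'_\beta$. By Lemma~\ref{witt},
$$ n\kappa=|T:A\cap B|\ge q^{2(j+j')t-O(1)}\ge n^2q^{-O(1)}. $$
So $n/\kappa$ is small in this case too, and Theorem~\ref{main} is proved.

\section{Proof of Corollaries~\ref{sums} and~\ref{diam}}\label{secCor}

Let $G=HV$, $\alpha=0$ and $\beta=v$. By Lemma~\ref{affine}, $\lambda=\Lambda(H,v)$ and $m\le\mu(H,v)$.
The lower bound in Corollary~\ref{sums} therefore follows from Section~\ref{secElem}.
If $\mu(H,v)\ge|V|^\delta$, then the same lemma gives $m\ge|V|^{\delta/2}$ and $f\ge|V|^\delta$.
When $H$ is irreducible, $G$ is primitive and we apply Theorem~\ref{main}.
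When $H\le\GL_D(q)$, we have $G\le\GL_{D+1}(q)$ and we apply Theorem~\ref{linear}.

For Corollary~\ref{diam}, note that every entry of the matrix $\mathcal T^j$ differs from $1/n$ by at most $\lambda^j$.
If $\lambda\le n^{-\epsilon}$ and $j>1/\epsilon$, all entries are positive, so any two vertices are joined by a directed walk of length $j$.
Finally, if $K\le H$ acts irreducibly and nontrivially, then the vectors $kv-v$, $k\in K$, span $V$ for every $v\ne0$.
So the last hypothesis of the corollary gives $\mu(H,v)\ge|V|^\delta$ for all nonzero $v$, and hence $m\ge|V|^{\delta/2}$.

\section{Orbital graphs with large eigenvalues}\label{secExamples}

We finish with examples showing that the condition on $m$ cannot be replaced by a condition on the diameter, on the valency, or on the group alone.

Fix $a\ge2$ and let $b\to\infty$. Let $V$ be the space of $a\times b$ matrices over $\F_2$, and let $H=\GL_a(2)\times\GL_b(2)$.
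The orbits of $H$ are the sets of matrices of a given rank. All nonzero orbits on $V$ and on $V^*$ have size at least $2^b=|V|^{1/a}$,
and all orbital graphs have diameter at most $a$.
If $v$ has rank less than $a$, then its orbit under $\GL_b(2)$ lies in a proper subspace.
So $\mu(H,v)\le|\GL_a(2)|$, and $\lambda$ is bounded away from zero by Corollary~\ref{sums}.
If $v$ has rank $a$, then its orbit contains more than a quarter of $V$, and Proposition~\ref{elementary} gives $\lambda\le2|V|^{-1/(2a)}$.

The same contrast occurs for almost simple groups. Let $\Alt(t)$ act on $j$-subsets, with $j\ge2$ fixed.
For the disjointness graph, Proposition~\ref{elementary} gives $\lambda=O(t^{-1/2})$. Every other orbital graph has $m\le j$, and so $\lambda>1/(4j^2)$.

In unbounded dimension, large valency does not even imply bounded diameter.
Let $p$ be a large prime and $d=\lfloor\sqrt p\rfloor$. Let $H=\{\pm1\}\wr\Sym(d)$ act on $V=\F_p^d$, and take $v=(1,2,\dots,d)$.
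The orbit of $v$ has $2^dd!=|V|^{1/2-o(1)}$ elements. A step in the orbital graph changes the first coordinate by at most $d$,
so the diameter is at least $(p-1)/(2d)$. The subgroup responsible for this is the stabilizer of the first coordinate function, which has index $2d$.

\begin{thebibliography}{30}

\bibitem{BC} J. Bourgain, M.-C. Chang, A Gauss sum estimate in arbitrary finite fields. \emph{C. R. Math. Acad. Sci. Paris} \textbf{342} (2006), 643--646.

\bibitem{BG} J. Bourgain, A. Gamburd, Uniform expansion bounds for Cayley graphs of $\SL_2(\F_p)$. \emph{Ann. of Math.} (2) \textbf{167} (2008), 625--642.

\bibitem{BGK} J. Bourgain, A. A. Glibichuk, S. V. Konyagin, Estimates for the number of sums and products and for exponential sums in fields of prime order.
\emph{J. London Math. Soc.} (2) \textbf{73} (2006), 380--398.

\bibitem{Cameron} P. J. Cameron, Permutation groups. Cambridge University Press, 1999.

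\bibitem{DJ} J. Dymara, T. Januszkiewicz, Cohomology of buildings and their automorphism groups. \emph{Invent. Math.} \textbf{150} (2002), 579--627.

\bibitem{EMPS} S. Eberhard, B. Murphy, L. Pyber, E. Szab\'o, Growth in linear groups. ArXiv:2107.06674.

\bibitem{Gill} N. Gill, Quasirandom group actions. ArXiv:1302.1186.

\bibitem{Gluck} D. Gluck, Sharper character value estimates for groups of Lie type. \emph{J. Algebra} \textbf{174} (1995), 229--266.

\bibitem{GLS} D. Gorenstein, R. Lyons, R. Solomon, The classification of the finite simple groups, Number 3. American Mathematical Society, 1998.

\bibitem{Higman} D. G. Higman, Intersection matrices for finite permutation groups. \emph{J. Algebra} \textbf{6} (1967), 22--42.

\bibitem{KL} P. Kleidman, M. Liebeck, The subgroup structure of the finite classical groups. Cambridge University Press, 1990.

\bibitem{LS} V. Landazuri, G. M. Seitz, On the minimal degrees of projective representations of the finite Chevalley groups.
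\emph{J. Algebra} \textbf{32} (1974), 418--443.

\bibitem{LMT} M. W. Liebeck, D. Macpherson, K. Tent, Primitive permutation groups of bounded orbital diameter.
\emph{Proc. Lond. Math. Soc.} (3) \textbf{100} (2010), 216--248.

\bibitem{ONS} M. W. Liebeck, C. E. Praeger, J. Saxl, On the O'Nan--Scott theorem for finite primitive permutation groups.
\emph{J. Austral. Math. Soc. Ser. A} \textbf{44} (1988), 389--396.

\bibitem{LPS} M. W. Liebeck, C. E. Praeger, J. Saxl, The maximal factorizations of the finite simple groups and their automorphism groups.
\emph{Mem. Amer. Math. Soc.} \textbf{86} (1990), no. 432.

\bibitem{LSh} M. W. Liebeck, A. Shalev, Simple groups, permutation groups, and probability. \emph{J. Amer. Math. Soc.} \textbf{12} (1999), 497--520.

\bibitem{Lu} F. L\"ubeck, Small degree representations of finite Chevalley groups in defining characteristic.
\emph{LMS J. Comput. Math.} \textbf{4} (2001), 135--169.

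\bibitem{MS} A. Mar\'oti, S. V. Skresanov, Bounds for the diameters of orbital graphs of affine groups. ArXiv:2205.03593.

\bibitem{P} S. Peluse, On exponential sums over orbits in $\F_p^d$. ArXiv:1606.03495.

\bibitem{Re} K. Rekv\'enyi, On the orbital diameter of primitive affine groups. ArXiv:2409.15960.

\bibitem{SX} P. Sarnak, X. Xue, Bounds for multiplicities of automorphic representations. \emph{Duke Math. J.} \textbf{64} (1991), 207--227.

\bibitem{Sk} S. V. Skresanov, On a polynomial bound for the orbital diameter of primitive affine groups. ArXiv:2305.03460.

\bibitem{Tao} T. Tao, Expansion in finite simple groups of Lie type. Graduate Studies in Mathematics, 164. American Mathematical Society, 2015.

\end{thebibliography}
\end{document}
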